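\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[mathscr]{euscript}
\usepackage[T1]{fontenc}
\usepackage[textwidth=15cm,hcentering]{geometry}
\usepackage[colorlinks]{hyperref}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\oper}{\mathscr}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}

\title{Topological Hochschild homology of the Johnson-Wilson ring spectra}
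\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the topological Hochschild homology of an even $\oper{E}_2$-ring spectrum whose $BP$-homology is ind-smooth. The answer is an explicit flat lattice in a rational de Rham algebra. We then show that $\THH(E(n))$ is a sum of $n+1$ indecomposable modules. As a consequence, the splitting into $2^n$ chromatic localizations conjectured by Ausoni and Richter fails for every $n\geq 2$, although the predicted summands are the layers of a filtration.
\end{abstract}

\maketitle

\tableofcontents

The subject of this paper is the topological Hochschild homology of the Johnson-Wilson spectrum $E(n)$, whose coefficient ring is $\Z_{(p)}[v_1,\ldots,v_{n-1},v_n^{\pm1}]$. Write $L_i$ for localization at $K(0)\vee\ldots\vee K(i)$. In height one, the work of McClure and Staffeldt \cite{MS} gives a splitting
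\[\THH(E(1))\simeq E(1)\vee\Sigma^{2p-1}L_0E(1).\]
Ausoni and Richter \cite{AR} computed the Morava $K$-theories of $\THH(E(n))$ at odd primes, assuming that $E(n)$ is an $\oper{E}_3$-ring. They conjectured that the pattern continues, in the manner of the chromatic splitting conjecture:
\begin{equation}\label{conjecture}\tag{$*$}
\THH(E(n))\simeq\bigvee_{S\subset\{1,\ldots,n\}}\Sigma^{\|S\|}L_{n-\max S}E(n).
\end{equation}
Here $\|S\|=\sum_{j\in S}(2p^j-1)$ and $\max\varnothing=0$. There would thus be one copy of $E(n)$, and $2^{n-i-1}$ copies of $L_iE(n)$ for each $i<n$. The case $n=2$ is stated in \cite{AR} as a theorem, under the assumption that $E(2)$ is an $\oper{E}_\infty$-ring.

We determine $\THH(E(n))$ at all heights and all primes, and we find that \eqref{conjecture} is false as soon as $n\geq 2$.

Our method comes from Horel \cite{Horel}. He computes the $K$-homology of the factorization homology $\int_MA$ with a spectral sequence that starts from the higher Hochschild homology of the commutative algebra $K_*A$. When $A$ is a Lubin-Tate spectrum and $K$ is the Morava $K$-theory of the same height, $K_*A$ is ind-\'etale and the spectral sequence is trivial. This sees a single chromatic layer, whereas \eqref{conjecture} concerns the way the layers are attached to each other. We therefore run the argument with $K=BP$. The algebra $BP_*E(n)$ is not ind-\'etale, but we prove in \ref{examples} that it is ind-smooth. For the manifold $S^1\times\mathbb{R}$, this makes the $\mathrm{E}^2$-page flat and forces a collapse. In the third section we deduce the following.

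\begin{theo*}{(\ref{homotopy})}
Let $R$ be a $p$-local $\oper{E}_2$-ring with even homotopy groups, such that $BP_*R$ is a filtered colimit of smooth $BP_*$-algebras. Let $\ell_j\in R_*\otimes\Q$ be the coefficients of the logarithm of its $p$-typical formal group law. Then $\pi_*\THH(R)$ is the subring $\D^*$ of the de Rham algebra of $R_*\otimes\Q$ generated by $R_*$, $dR_*$ and the forms $d\ell_j$. It is flat over $R_*$.
\end{theo*}

This applies to the Lubin-Tate spectrum, and to every $\oper{E}_2$-form of $E(n)$ in the sense of \ref{forms}. Such forms exist for all $n$ and $p$ by a theorem of Hahn and Wilson \cite{HW}. In the fourth section, we compare this answer with the conjecture.

\begin{theo*}{(\ref{filtration}, \ref{no splitting})}
Let $R$ be an $\oper{E}_2$-form of $E(n)$. The $R$-module $\THH(R)$ has a finite filtration whose layers add up to the right hand side of \eqref{conjecture}. However, for $0<i<n$, no suspension of $L_iR$ is a retract of $\THH(R)$, even as a spectrum.
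\end{theo*}

The conjecture also fails for the standard $E(n)$ with any of its $\oper{E}_1$-$MU$-algebra structures (see \ref{MU algebras}). Since we contradict the decomposition of $\THH(E(2))$ stated in \cite{AR}, we exhibit in \ref{height two} a relation which shows the discrepancy directly.

One could hope to repair \eqref{conjecture} by using other localizations, such as $v_i^{-1}E(n)$. In the fifth section, we rule this out by finding all the module summands.

\begin{theo*}{(\ref{summands})}
Let $R$ be an $\oper{E}_2$-form of $E(n)$. There is an equivalence of $R$-modules
\[\THH(R)\simeq T_0\vee T_1\vee\ldots\vee T_n\]
where $\pi_*T_k=\D^k$ is flat of rank $\binom{n}{k}$. Each $T_k$ is indecomposable, and every $R$-module retract of $\THH(R)$ is equivalent to a wedge of some of the $T_k$.
\end{theo*}

The proof rests on a transcendence statement. After completion at the prime ideal $(p)$, the infinitely $p$-divisible $1$-forms make up a line. We show with the Gross-Hopkins period map that this line satisfies no algebraic equation over $R_*$.

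\subsection*{Related work}

The closest work is \cite{AR}. The description of $K(h)_*\THH(E(n))$ that we recover in \ref{Morava} is due to Ausoni and Richter at odd primes, and the layers of our filtration are the ones they predicted. The case of $KU$ is treated by Stonek \cite{Stonek}. The use of the forms $d\ell_j$ is taken from Rognes' description of $\pi_*\THH(BP)$ and its circle action \cite{Rognes}. Descent from $\THH(MU)$, which is another way of bringing differential forms into such calculations, is developed in \cite{HRW}. Computations of $\THH(BP\langle n\rangle)$ with coefficients can be found in \cite{AKCH} and \cite{AKC}. Our transcendence statement was suggested by the theorem of Coleman, Gouv\^ea and Jochnowitz \cite{CGJ} that the Eisenstein series $E_2$ is not overconvergent.

\section*{Conventions}

We fix a prime $p$, which may be $2$, and all spectra are $p$-local. We set $K(0)=H\Q$ and we write $R_*$ for $\pi_*R$.

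For a ring concentrated in even degrees, smoothness, prime ideals and fraction fields refer to the underlying ungraded ring. We write $\Omega^*_{B/A}$ for the de Rham algebra, and we omit $A$ when it is $\Z_{(p)}$. The form $a_0\,da_1\ldots da_k$ has degree $k+\sum|a_i|$. The \emph{Euler derivation} $\varepsilon$ is defined on homogeneous elements by $\varepsilon(a)=\frac{|a|}{2}a$. We also view it as a linear functional on $1$-forms.

\section{Recollection on $BP$-homology and Hochschild homology}

We write $BP_*=\Z_{(p)}[x_1,x_2,\ldots]$, where the $x_j$ are the Hazewinkel generators. The letter $v$ is reserved for their images in other rings. We set $x_0=p$, $I_0=0$ and $I_h=(p,x_1,\ldots,x_{h-1})$. The coefficients $m_j\in BP_*\otimes\Q$ of the logarithm satisfy $m_0=1$ and
\begin{equation}\label{Hazewinkel}
p\,m_j=\sum_{i=0}^{j-1}m_i\,x_{j-i}^{p^i}.
\end{equation}
By induction, $p^jm_j$ lies in $BP_*$ and is congruent to a power of $x_1$ modulo $p$. We have $BP_*BP=BP_*[t_1,t_2,\ldots]$. With $t_0=1$, the right unit is given by
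\begin{equation}\label{right unit}
\eta_R(m_j)=\sum_{i=0}^{j}m_i\,t_{j-i}^{p^i}.
\end{equation}
All of this can be found in \cite[Appendix A2]{green}.

\begin{lemm}\label{triangular}
Let $h\geq0$, and reduce modulo $I_h$. For $1\leq j\leq h$, we have $\eta_R(x_j)=x_j$. For $j>h$, the element $\eta_R(x_j)$ is a polynomial over $BP_*/I_h$ in $t_1,\ldots,t_{j-h}$, and its derivative with respect to $t_{j-h}$ is, up to sign, a power of $x_h$.
\end{lemm}

\begin{proof}
For $h=0$, equations \eqref{Hazewinkel} and \eqref{right unit} show that $\eta_R(x_j)-pt_j$ only involves $t_1,\ldots,t_{j-1}$.

For $h\geq1$, the first claim is the invariance of $x_j$ modulo $I_j$. For the second, we use the identity
\[{\sum_{i\geq0,\,k\geq h}}^{\!\!F}\ t_i\,\eta_R(x_k)^{p^i}X^{p^{i+k}}\equiv{\sum_{i\geq0,\,k\geq h}}^{\!\!F}\ x_k\,t_i^{p^k}X^{p^{i+k}}\pmod{I_h}\]
of formal sums (see \cite[A2.2.6]{green}; the Araki and Hazewinkel generators agree modulo $p$). We compare the coefficients of $X^{p^j}$. By induction on $j$, we find that
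\[\eta_R(x_j)-x_ht_{j-h}^{p^h}+x_h^{p^{j-h}}t_{j-h}\]
is congruent to a polynomial in $t_1,\ldots,t_{j-h-1}$.
\end{proof}

\subsection*{Even rings}

\begin{defi}\label{forms}
An \emph{even ring} is an $\oper{E}_2$-ring spectrum $R$ with homotopy groups in even degrees, together with a map of homotopy ring spectra $BP\to R$. We denote by $v_j\in R_*$ and $\ell_j\in R_*\otimes\Q$ the images of $x_j$ and $m_j$.

We say that $R$ is an \emph{$\oper{E}_2$-form of $E(n)$} if $v_n$ is invertible and the map $\Z_{(p)}[v_1,\ldots,v_{n-1},v_n^{\pm1}]\to R_*$ is an isomorphism.
\end{defi}

Any $\oper{E}_2$-structure on the standard $E(n)$ gives an example. Hahn and Wilson \cite{HW} construct an $\oper{E}_3$-$MU$-algebra form of $BP\langle n\rangle$ for every $n$ and $p$, and inverting $v_n$ in it gives an unconditional example.

Given an even ring $R$, we always write $\Gamma=BP_*R$. We have
\begin{equation}\label{presentation}
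\Gamma=BP_*BP\otimes_{BP_*}R_*=\big(BP_*[t_1,t_2,\ldots]\otimes R_*\big)\big/\big(\eta_R(x_j)-v_j,\ j\geq1\big).
\end{equation}
This is a polynomial algebra over $R_*$, so it is faithfully flat over $R_*$. Rationally, $\Gamma\otimes\Q=BP_*\otimes R_*\otimes\Q$.

\subsection*{The spectral sequence}

The spectrum $\THH(R)=\int_{S^1\times\mathbb{R}}R$ is an $\oper{E}_1$-ring under $R$. The circle action gives an operator $\sigma$ of degree $1$ on its homotopy groups and on its $BP$-homology.

\begin{prop}\label{spectral sequence}
Let $R$ be an even ring such that $\Gamma$ is flat over $BP_*$. There is a strongly convergent spectral sequence of algebras
\[\mathrm{E}^2_{s,*}=\HH_s(\Gamma|BP_*)\implies BP_*\THH(R)\]
in which the $\mathrm{E}^2$-page has the shuffle product. The operator $\sigma$ is a $BP_*$-linear derivation of $BP_*\THH(R)$ with $\sigma^2=0$. For $a\in\Gamma$, the class $\sigma(a)$ has filtration at most $1$ and is represented by $1\otimes a$.
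\end{prop}

\begin{proof}
This is the case of $S^1\times\mathbb{R}$ in the spectral sequence of \cite[Section 5]{Horel}, with flatness in place of the K\"unneth hypothesis. For this manifold it can be built, following B\"okstedt, from the skeleta of the cyclic bar construction, and we use that model.

Flatness identifies $BP_*(R^{\wedge(s+1)})$ with the $(s+1)$-fold tensor power of $\Gamma$ over $BP_*$, which gives the $\mathrm{E}^2$-page. Since $R$ is an $\oper{E}_2$-ring, the cyclic bar construction is a simplicial $\oper{E}_1$-ring, and the circle acts on its realization by $\oper{E}_1$-maps. This gives the products and the Leibniz rule. The operator $\sigma^2$ is a multiple of the Hopf map $\eta$, which acts by zero on $BP$-homology. For the last claim and further details, see \cite[Section 3]{MS} and \cite[Sections 4 and 5]{AnR}.
\end{proof}

\section{Smoothness}

\begin{defi}
An even ring $R$ is \emph{smooth} if $\Gamma$ is a filtered colimit of smooth $BP_*$-algebras.
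\end{defi}

In that case, $\Gamma$ is flat over $BP_*$, and $R_*\subset\Gamma$ is torsion-free. By \eqref{presentation}, smoothness only depends on the $BP_*$-algebra $R_*$.

\begin{prop}\label{criterion}
Let $R$ be an even ring such that $R_*$ is smooth over $\Z_{(p)}$. Assume that for each prime ideal $\mathfrak{q}$ of $R_*$ containing $p$, there is an integer $h\geq 1$ such that
\begin{itemize}
\item $v_1,\ldots,v_{h-1}\in\mathfrak{q}$ and $v_h\notin\mathfrak{q}$,
\item $dv_1,\ldots,dv_{h-1}$ are linearly independent in $\Omega^1_{R_*}\otimes k(\mathfrak{q})$.
\end{itemize}
Then $R$ is smooth.
\end{prop}

\begin{proof}
We first observe that $dv_1,\ldots,dv_h$ are independent at $\mathfrak{q}$. Indeed, $\varepsilon(dv_j)=(p^j-1)v_j$ vanishes in $k(\mathfrak{q})$ for $j<h$ and does not vanish for $j=h$. Moreover, $p$ and the $v_j$ generate the unit ideal, so the integers $h$ are bounded by some $N$.

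For $r\geq N$, let $P_r=BP_*[t_1,\ldots,t_r]\otimes R_*$. This is a smooth $BP_*$-algebra. Let $\Gamma_r$ be its quotient by the elements
\[f_j=\eta_R(x_j)-v_j,\qquad 1\leq j\leq r.\]
By \eqref{presentation}, $\Gamma$ is the colimit of the $\Gamma_r$. By the Jacobian criterion, it is enough to check that, for each prime $\mathfrak{p}$ of $\Gamma_r$, the forms $df_1,\ldots,df_r$ are independent in
\[\Omega^1_{P_r/BP_*}\otimes k(\mathfrak{p})=\big(\Omega^1_{R_*}\otimes k(\mathfrak{p})\big)\oplus\bigoplus_{i=1}^r k(\mathfrak{p})\,dt_i.\]

If $p\notin\mathfrak{p}$, set $h=0$. Otherwise, let $h$ be the integer attached to the prime of $R_*$ under $\mathfrak{p}$. The congruences $\eta_R(x_j)\equiv x_j$ modulo $I_j$ show inductively that $\mathfrak{p}$ contains $I_h$ and does not contain $x_h$.

We now apply \ref{triangular}. For $j\leq h$, we have $df_j=-dv_j$ at $\mathfrak{p}$, and these forms are independent and involve no $dt_i$. For $j>h$, the form $df_j$ has a nonzero coefficient on $dt_{j-h}$ and involves no $dt_i$ with $i>j-h$. The independence follows.
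\end{proof}

\begin{coro}\label{examples}
Every $\oper{E}_2$-form of $E(n)$ is smooth. So is the Lubin-Tate spectrum $E_n$ of the Honda formal group over $\mathbb{F}_{p^n}$.
\end{coro}

\begin{proof}
For a form of $E(n)$, we always have $h\leq n$, and $dv_1,\ldots,dv_n$ is a basis of $\Omega^1_{R_*}$. So \ref{criterion} applies.

The formal group law of $E_n$ is induced from that of the standard $E(n)$ along the map
\[E(n)_*\to W(\mathbb{F}_{p^n})[[u_1,\ldots,u_{n-1}]][\beta^{\pm1}],\qquad v_i\mapsto u_i\beta^{p^i-1},\quad v_n\mapsto\beta^{p^n-1}.\]
This map is an \'etale extension followed by a base change of the completion of an excellent ring. It is therefore regular, hence ind-smooth by Popescu's theorem \cite{Popescu}. Thus $BP_*E_n$ is ind-smooth over $BP_*BP\otimes_{BP_*}E(n)_*$, and the proof of \ref{criterion} applies to the latter algebra.
\end{proof}

The same triangular system describes the differentials in each height. For $h=n$, the next statement expresses the \'etaleness on which \cite{Horel} is based.

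\begin{prop}\label{fibers}
Let $R$ be an $\oper{E}_2$-form of $E(n)$ and let $0\leq h\leq n$. Set $\Gamma(h)=x_h^{-1}\Gamma/I_h$. Then $\Gamma(h)\otimes_\Gamma\Omega^1_{\Gamma/BP_*}$ is a free $\Gamma(h)$-module with basis $dt_1,\ldots,dt_{n-h}$.
\end{prop}

\begin{proof}
By \eqref{presentation}, this module has generators $dv_1,\ldots,dv_n$ and $dt_i$ for $i\geq 1$, and relations $d\eta_R(x_j)=dv_j$ for $j\geq1$. For $j>n$, the form $dv_j$ stands for a combination of $dv_1,\ldots,dv_n$.

We use \ref{triangular} again. The relations with $j\leq n$ express $dv_1,\ldots,dv_n$ in terms of $dt_1,\ldots,dt_{n-h}$. For $j>n$, the $j$-th relation then expresses $dt_{j-h}$ in terms of the $dt_i$ with $i<j-h$. Each relation eliminates one generator, and the remaining generators are those of the statement.
\end{proof}

\section{Computations}

In this section, $R$ is a smooth even ring and $T=\THH(R)$.

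\begin{prop}\label{BP homology}
The formula $a_0\,da_1\ldots da_k\mapsto a_0\,\sigma(a_1)\ldots\sigma(a_k)$ defines a ring isomorphism
\[\Omega^*_{\Gamma/BP_*}\to BP_*T.\]
Each $\Omega^k_{\Gamma/BP_*}$ is flat over $\Gamma$.
\end{prop}

\begin{proof}
The Hochschild-Kostant-Rosenberg theorem \cite[Theorem 3.4.4]{Loday} passes to filtered colimits. So the $\mathrm{E}^2$-page of \ref{spectral sequence} is the algebra $\Omega^*_{\Gamma/BP_*}$. This is a filtered colimit of projective modules over smooth algebras, so it is flat over $\Gamma$. It is generated by the columns $s=0$ and $s=1$, on which all differentials vanish. Hence the spectral sequence collapses. In particular, $BP_*T$ is torsion-free, and its filtration $0$ part is $\Gamma$.

Let $a,b\in\Gamma$. The associated graded ring is graded commutative, so $\sigma(a)b-b\sigma(a)$ has filtration $0$. This element has odd degree and $\Gamma$ is even, so it is zero. Applying $\sigma$ to this equation, we get
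\[\sigma(a)\sigma(b)+\sigma(b)\sigma(a)=0.\]
Since there is no torsion, we also have $\sigma(a)^2=0$. As $\sigma$ is a $BP_*$-linear derivation, the formula of the statement defines a ring map. This map is an isomorphism on associated graded rings.
\end{proof}

\begin{defi}
We set $\lambda_j=d\ell_j$. This is an element of degree $2p^j-1$ in $\Omega^1_{R_*}\otimes\Q$. We denote by $\D^*=\bigoplus_k\D^k$ the subring of $\Omega^*_{R_*}\otimes\Q$ generated by $R_*$, $dR_*$ and the $\lambda_j$. Here $\D^k$ consists of $k$-forms.
\end{defi}

\begin{theo}\label{homotopy}
There is an isomorphism of $R_*$-algebras
\[\pi_*\THH(R)\cong\D^*\]
under which $\sigma$ corresponds to $d$. The $R_*$-module $\D^1$ is flat, and $\D^k=\Lambda^k\D^1$.
\end{theo}

\begin{proof}
The spectrum $T$ is an $R$-module and $BP\wedge R$ is a free $R$-module. Hence
\[BP_*T\cong\Gamma\otimes_{R_*}\pi_*T.\]
In particular, $\pi_*T$ is a subring of $BP_*T$. By \ref{BP homology}, it is graded commutative and torsion-free, and $\sigma$ induces a ring map
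\[\Omega^*_{R_*}\otimes\Q\to\pi_*T\otimes\Q.\]
Since $\Gamma\otimes\Q=BP_*\otimes R_*\otimes\Q$, applying $\Gamma\otimes_{R_*}-$ to this map gives the rationalization of the isomorphism \ref{BP homology}. By faithful flatness, the map is an isomorphism.

We may thus regard $\pi_*T$ as a subring of $\Omega^*_{R_*}\otimes\Q$. Again by \ref{BP homology}, $\Gamma\otimes_{R_*}\pi_*T$ is the subring of $\Gamma\otimes_{R_*}\Omega^*_{R_*}\otimes\Q$ generated by $\Gamma$, $dR_*$ and the $dt_j$. Now we differentiate \eqref{right unit} relative to $BP_*$, and we obtain
\begin{equation}\label{change of basis}
\lambda_j=dt_j+\sum_{i=1}^{j-1}(p^im_i)\,t_{j-i}^{p^i-1}\,dt_{j-i}.
\end{equation}
The coefficients lie in $\Gamma$. So $\lambda_1,\ldots,\lambda_j$ and $dt_1,\ldots,dt_j$ span the same $\Gamma$-module for each $j$. Therefore the submodules $\pi_*T$ and $\D^*$ agree after tensoring with $\Gamma$, which implies that they are equal.

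We have also shown that $\Gamma\otimes_{R_*}\D^k\cong\Omega^k_{\Gamma/BP_*}$. The last two claims follow by faithfully flat descent.
\end{proof}

\begin{exa}
Let $R$ be an $\oper{E}_2$-form of $E(1)$ with $v_j=0$ for $j>1$. Then $\ell_j=p^{-j}v_1^{1+p+\ldots+p^{j-1}}$, so $\lambda_j$ is a unit multiple of $p^{-j}dv_1$. We find $\D^*=R_*\oplus(R_*\otimes\Q)\,dv_1$, in agreement with \cite{MS}.
\end{exa}

For $S=\{j_1<\ldots<j_k\}$, we write $\lambda_S=\lambda_{j_1}\ldots\lambda_{j_k}$. This class has degree $\|S\|$.

\begin{coro}\label{Morava}
Let $R$ be an $\oper{E}_2$-form of $E(n)$.
\begin{enumerate}
\item For $0\leq h\leq n$, the maps $\lambda_S:\Sigma^{\|S\|}R\to T$ with $S\subset\{1,\ldots,n-h\}$ induce an isomorphism $\bigoplus_S\Sigma^{\|S\|}K(h)_*R\cong K(h)_*T$.
\item The fiber of $\D^1$ at the prime ideal $(p)$ of $R_*$ has dimension $n-1$.
\end{enumerate}
\end{coro}

\begin{proof}
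By \ref{fibers} and \eqref{change of basis}, the forms $\lambda_1,\ldots,\lambda_{n-h}$ are a basis of $\Gamma(h)\otimes_{R_*}\D^1$. The modules $BP_*R$ and $BP_*T$ are flat over $BP_*$, so $K(h)_*R$ and $K(h)_*T$ are obtained from them by tensoring with $K(h)_*$. This gives (1). The ring $\Gamma(1)$ is faithfully flat over $v_1^{-1}R_*/p$, which gives (2).
\end{proof}

\section{The chromatic filtration}

From now on, $R$ is an $\oper{E}_2$-form of $E(n)$ and $T=\THH(R)$. The spectrum $R$ is Landweber exact, and every $R$-module is $L_n$-local. We use the smash product and localization theorems, for which we refer to \cite[Section 7.5]{orange}.

\begin{theo}\label{filtration}
There is a sequence of $R$-modules
\[T=C_0\to C_1\to\ldots\to C_{n+1}=0\]
such that the fiber of $C_j\to C_{j+1}$ is $\bigvee_S\Sigma^{\|S\|}L_{n-j}R$, where $S$ runs over the subsets of $\{1,\ldots,n\}$ with $\max S=j$.
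\end{theo}

\begin{proof}
We construct $C_j$ by induction, with the following two properties.
\begin{itemize}
\item $C_j$ is $L_{n-j}$-local.
\item For $h\leq n-j$, the map $K(h)_*T\to K(h)_*C_j$ is surjective. Its kernel is the sum of the summands of \ref{Morava} with $\max S<j$.
\end{itemize}
These hold for $C_0=T$. Assume that $C_j$ has been constructed. The classes $\lambda_S$ with $\max S=j$ give $R$-module maps $\Sigma^{\|S\|}R\to C_j$. Since $C_j$ is local, they extend to a map
\[\bigvee_{\max S=j}\Sigma^{\|S\|}L_{n-j}R\to C_j.\]
Let $C_{j+1}$ be the cofiber. For $h\leq n-j$, this map induces on $K(h)$-homology the inclusion of the summands with $\max S=j$. This proves the second property for $C_{j+1}$.

For $h=n-j$, no summand remains. So $C_{j+1}$ is $L_{n-j}$-local and $K(n-j)$-acyclic. By the chromatic fracture square, it is $L_{n-j-1}$-local if $j<n$, and it is zero if $j=n$.
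\end{proof}

\begin{lemm}\label{torsion}
For $0<i<n$, the groups $\pi_*L_iR$ contain nonzero $p$-torsion.
\end{lemm}

\begin{proof}
By the localization theorem, the fiber of $\mathbb{S}\to L_i\mathbb{S}$ has $BP$-homology $\Sigma^{-i-1}BP_*/(p^\infty,x_1^\infty,\ldots,x_i^\infty)$. Since $R$ is Landweber exact and $R_*$ is torsion-free, we get an exact sequence
\[0\to R_*\to\pi_*L_iR\to\Sigma^{-i}R_*/(p^\infty,v_1^\infty,\ldots,v_i^\infty)\to0.\]
The last term is nonzero because $i<n$. Each of its elements is killed by a power of $p$ and, because $i>0$, by a power of $v_1$. If $\pi_*L_iR$ were torsion-free, it would embed in $R_*[1/p]\cap R_*[1/v_1]=R_*$, and the last term would vanish.
\end{proof}

\begin{coro}\label{no splitting}
For $0<i<n$, no suspension of $L_iR$ is a retract of the spectrum $\THH(R)$, or of the cofiber of the unit $R\to\THH(R)$. In particular, \eqref{conjecture} is false for all $n\geq2$.
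\end{coro}

\begin{proof}
By \ref{homotopy}, these two spectra have homotopy groups $\D^*$ and $\bigoplus_{k>0}\D^k$, which are torsion-free. We conclude by \ref{torsion}.
\end{proof}

\begin{rem}\label{height two}
For $n=2$, the filtration gives a cofiber sequence
\[\Sigma^{2p-1}L_1R\xrightarrow{\lambda_1}C_1\to\Sigma^{2p^2-1}L_0R\vee\Sigma^{2p^2+2p-2}L_0R\]
where $C_1$ is the cofiber of the unit. The decomposition stated in \cite{AR} would follow from a splitting of this sequence. One can see by hand that it does not split. Differentiating \eqref{Hazewinkel}, we find
\begin{align*}
dv_1&=p\lambda_1,\qquad dv_2=p\lambda_2-(p+1)v_1^p\lambda_1,\\
dv_3&=p\lambda_3-v_2^p\lambda_1-v_1^{p^2}\lambda_2-v_1v_2^{p-1}dv_2-(p^2\ell_2)v_1^{p^2-1}dv_1.
\end{align*}
These relations already hold in $\pi_*\THH(BP)$, see \cite{Rognes}. In our case, $dv_3$ is a combination of $dv_1$ and $dv_2$, and $v_2$ is invertible. Hence $\lambda_1$ lies in $(p,v_1)\D^1$. On the other hand, the even part of $\pi_*L_1R$ is $R_*$, and $1$ does not lie in $(p,v_1)R_*$.
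\end{rem}

The standard $E(n)$ admits $\oper{E}_1$-$MU$-algebra structures \cite{Angeltveit}. The disproof extends to these, with no commutativity assumption.

\begin{prop}\label{MU algebras}
Let $A$ be the standard $E(n)$, with any $\oper{E}_1$-$MU$-algebra structure. Then $\pi_*\THH(A)$ is torsion-free. In particular, \eqref{conjecture} fails for $A$ if $n\geq2$.
\end{prop}

\begin{proof}
The ring $BP_*A=BP_*MU\otimes_{MU_*}A_*$ is a quotient of $v_n^{-1}BP_*MU$. It is the ring \eqref{presentation}, so it is ind-smooth by the proof of \ref{criterion}. The skeletal spectral sequence for $BP_*\THH(A)$ thus has the torsion-free $\mathrm{E}^2$-page $\Omega^*_{BP_*A/BP_*}$.

This spectral sequence is a module over the one for $MU$. The latter has $\mathrm{E}^2$-page $\Omega^*_{BP_*MU/BP_*}$ and collapses, being generated by its first two columns. The element $v_n$ acts invertibly, and $\Omega^*_{BP_*A/BP_*}$ is generated by the permanent cycle $1$ over $v_n^{-1}\Omega^*_{BP_*MU/BP_*}$. Hence all differentials vanish and $BP_*\THH(A)$ is torsion-free.

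Since $\THH(A)$ is an $MU$-module, its homotopy groups inject into its $BP$-homology. Finally, the proof of \ref{torsion} applies to $A$.
\end{proof}

\section{Indecomposability}

Let $F$ be the fraction field of $R_*$ and let $V=F\otimes_{R_*}\Omega^1_{R_*}$. This is a vector space of dimension $n$. Let $\O$ be the completion of the local ring of $R_*$ at $(p)$. It is a complete discrete valuation ring with uniformizer $p$. We write $\widehat{V}=\O[1/p]\otimes_FV$.

The $\O$-module $\O\otimes_{R_*}\D^1$ is torsion-free, and it spans $\widehat{V}$. A torsion-free module of finite rank over a complete discrete valuation ring is the direct sum of a divisible module and a free module \cite[Theorem 20]{Kaplansky}. By \ref{Morava}(2), we therefore have
\begin{equation}\label{line}
\O\otimes_{R_*}\D^1=\Delta\oplus N
\end{equation}
where $N$ is free of rank $n-1$ and $\Delta$ is a line in $\widehat{V}$. This line is the maximal divisible submodule.

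\begin{lemm}\label{Euler}
The functional $\varepsilon$ does not vanish on $\Delta$.
\end{lemm}

\begin{proof}
If it did, the image of $\O\otimes_{R_*}\D^1$ under $\varepsilon$ would be $\varepsilon(N)$, a finitely generated submodule of $\O[1/p]$. But $\varepsilon(\lambda_j)=(p^j-1)\ell_j$ has valuation $-j$, because $p^j\ell_j$ is congruent to a power of $v_1$ modulo $p$.
\end{proof}

\subsection*{The period map}

Let $W=W(\overline{\mathbb{F}}_p)$, $\K=W[1/p]$ and $A=W[[u_1,\ldots,u_{n-1}]][\beta^{\pm1}]$. We embed $R_*$ in $A$ by the formulas
\[v_i\mapsto u_i\beta^{p^i-1}\quad(i<n),\qquad v_n\mapsto\beta^{p^n-1}.\]
The resulting formal group is a universal deformation of a formal group of height $n$ over $\overline{\mathbb{F}}_p$. So the Morava stabilizer group $G$ acts continuously on $A$ by graded $W$-algebra automorphisms. For $g\in G$, the formal group law over $A$ is strictly isomorphic to its image under $g$.

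Let $Y$ be the product of the open unit polydisk, with coordinates $u_i$, and of the multiplicative group, with coordinate $\beta$. We regard it as a rigid analytic space over $\K$ with an action of $G$.

\begin{theo}[Gross-Hopkins]\label{period}
There is an \'etale map $\Phi:Y\to\mathbb{A}^n_\K-\{0\}$ whose coordinates are homogeneous of degree $-1$ in $\beta$. It is equivariant for a linear action of $G$ on $\K^n$, and this action identifies $\K\otimes_{\Q_p}\mathrm{Lie}(G)$ with $\mathfrak{gl}_n(\K)$.
\end{theo}

\begin{proof}
See \cite[Theorem 1]{GH1} and \cite{GH2}. The result is stated there as an \'etale equivariant map from the polydisk to $\mathbb{P}^{n-1}$, along which $\O(1)$ pulls back to the Lie algebra of the universal deformation. The map $\Phi$ is the induced map of $\mathbb{G}_m$-torsors. See also \cite{DH}.
\end{proof}

\begin{prop}\label{generic}
No nonzero homogeneous polynomial function on $V$, with coefficients in $F$, vanishes on $\Delta$.
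\end{prop}

\begin{proof}
Let $\Omega_A$ be the module of continuous differentials of $A$ over $W$. It is free on the $du_i$ and $d\beta$. Since $p^n-1$ is a unit, it coincides with $A\otimes_{R_*}\Omega^1_{R_*}$. The module $\D_A=A\otimes_{R_*}\D^1$ is the submodule of $\Omega_A[1/p]$ generated by $\Omega_A$ and the $\lambda_j$.

\emph{Step 1: the line is $G$-invariant.} Let $g\in G$. By \eqref{right unit}, the strict isomorphism attached to $g$ provides elements $s_0=1,s_1,s_2,\ldots$ of $A$ such that $g(\ell_j)=\sum_i\ell_is_{j-i}^{p^i}$. Hence
\[g(\lambda_j)=\sum_i\Big(s_{j-i}^{p^i}\,\lambda_i+(p^i\ell_i)\,s_{j-i}^{p^i-1}\,ds_{j-i}\Big)\]
lies in $\D_A$, and $G$ preserves $\D_A$. Let $B$ be the completion of the local ring of $A$ at $(p)$. The group $G$ acts on $B\otimes_A\D_A$, so it preserves the maximal divisible submodule. By \eqref{line}, this submodule is the line $B\otimes_\O\Delta$.

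Fix $e\geq1$, and let $J\subset\Sym^e_A(\Omega_A^\vee)$ be the submodule of polynomials that vanish on this line. It is finitely generated and $G$-stable. We assume that $J\neq0$ and we look for a contradiction.

\emph{Step 2: we differentiate the action.} Let $y_0\in Y(\K)$ be the point $u_i=0$, $\beta=1$. By \ref{period}, $\Phi$ identifies an affinoid neighborhood $U$ of $y_0$ with a closed polydisk in $\mathbb{A}^n_\K$. By continuity, $U$ is stable under an open subgroup of $G$. We use $\Phi$ to trivialize the tangent bundle of $U$. Then $J$ generates a submodule
\[J_U\subset\mathscr{O}(U)\otimes_\K\Sym^e(\K^n),\]
where $\mathscr{O}(U)$ is the ring of analytic functions on $U$. This submodule is stable under the open subgroup, which acts by linear substitutions. It is closed, like any submodule of a finite module over an affinoid algebra.

For $\xi\in\mathrm{Lie}(G)$ and $P\in J_U$, the elements $p^{-r}(\exp(p^r\xi)P-P)$ converge, as $r\to\infty$, to the Lie derivative of $P$ along a linear vector field. So $J_U$ is stable under Lie derivative along $z\mapsto\xi z$ for every $\xi\in\mathrm{Lie}(G)$. By $\K$-linearity, the same is true for every $\xi\in\mathfrak{gl}_n(\K)$.

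\emph{Step 3: the fibers of $J$.} Let $y\in U(\K)$, let $z=\Phi(y)$, and let $J(y)\subset\Sym^e(\K^n)$ be the space of values at $y$ of the elements of $J_U$. If $\xi z=0$, the value at $y$ of the Lie derivative of $P$ is $-\xi\cdot P(y)$. Hence $J(y)$ is stable under every such $\xi$.

Complete $z$ to a basis $z,z_2,\ldots,z_n$ of $\K^n$. Then $J(y)$ is stable under the commuting nilpotent operators $z\,\partial/\partial z_i$ for $2\leq i\leq n$. In characteristic zero, their common kernel on $\Sym^e(\K^n)$ is spanned by $z^e$. So $J(y)$ contains $z^e$ whenever it is nonzero. By the homogeneity of $\Phi$, the vector field $\varepsilon=\beta\,\partial/\partial\beta$ takes the value $-z$ at $y$. We have shown that $J(y)\neq 0$ implies $\varepsilon(y)^e\in J(y)$.

\emph{Step 4: conclusion.} Choose $P_1,\ldots,P_r\in J$ forming a basis of $J$ over the fraction field of $A$. There is a nonzero $a\in A$ such that $P_1(y),\ldots,P_r(y)$ is a basis of $J(y)$ whenever $a(y)\neq0$. By Step 3, the element
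\[a\cdot P_1\wedge\ldots\wedge P_r\wedge\varepsilon^e\]
vanishes at every point of $U(\K)$. These points are dense in $U$, and $A$ injects into $\mathscr{O}(U)$, so this element is zero. Thus a nonzero multiple of $\varepsilon^e$ lies in $J$. This contradicts \ref{Euler}.

Therefore $J=0$. The proposition follows by clearing denominators.
\end{proof}

\subsection*{The summands}

\begin{prop}\label{endomorphisms}
Let $0\leq k\leq j\leq n$ and let $f:\D^j\to\D^k$ be an $R_*$-linear map. If $j>k$, then $f=0$. If $j=k$, then $f$ is multiplication by an element of $F$.
\end{prop}

\begin{proof}
The case $j=0$ is clear, so we assume that $j\geq1$. The map $f$ extends to an $F$-linear map $\Lambda^jV\to\Lambda^kV$. By \eqref{line} and \ref{homotopy}, the maximal divisible submodule of $\O\otimes_{R_*}\D^k$ is $\Delta\wedge\Lambda^{k-1}\widehat{V}$, which is to be read as $0$ for $k=0$. The map $\O\otimes f$ sends divisible elements to divisible elements. Hence, for every $w\in\Lambda^{j-1}V$, we have
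\[x\wedge f(x\wedge w)=0\qquad\text{for all }x\in\Delta.\]
The coordinates of the left hand side are quadratic forms in $x$ with coefficients in $F$. By \ref{generic}, they are zero. So the equation holds for all $x\in V$.

Let $\omega=y_1\wedge\ldots\wedge y_j$ be a nonzero decomposable element of $\Lambda^jV$. We get $y_i\wedge f(\omega)=0$ for every $i$, so $f(\omega)$ is divisible by $\omega$ in the exterior algebra. If $j>k$, this means that $f(\omega)=0$, and so $f=0$.

If $j=k$, every decomposable element is an eigenvector of $f$. Fix a basis of $V$. If two monomials of degree $k$ in this basis differ in a single factor, their sum is decomposable, so they have the same eigenvalue. Any two monomials are connected by a chain of such moves. Hence $f$ is a scalar.
\end{proof}

\begin{theo}\label{summands}
Let $R$ be an $\oper{E}_2$-form of $E(n)$. There is an equivalence of $R$-modules
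\[\THH(R)\simeq T_0\vee T_1\vee\ldots\vee T_n\]
with $\pi_*T_k=\D^k$, a flat module of rank $\binom{n}{k}$. We have $T_0\simeq R$ and $T_n\simeq\Sigma^{\|\{1,\ldots,n\}\|}L_0R$.

Every $R$-module retract of $\THH(R)$ is equivalent to $\bigvee_{k\in S}T_k$ for some $S\subset\{0,\ldots,n\}$. Each $T_k$ is indecomposable, and a decomposition of the $R$-module $\THH(R)$ has at most $n+1$ nonzero terms.
\end{theo}

\begin{proof}
The graded module $\D^k$ is flat and countably presented. By Lazard's theorem, it is a sequential colimit of finitely generated free modules, so it has a free resolution of length one. We realize this resolution by a map of free $R$-modules and we let $T_k$ be the cofiber. The inclusion $\D^k\subset\pi_*T$ is then induced by a map $T_k\to T$. By \ref{homotopy}, the sum of these maps is an equivalence.

It is clear that $T_0\simeq R$. The module $\D^n/p$ is flat over the domain $R_*/p$, and its generic fiber is zero by \ref{Morava}(2). Hence it vanishes. So $\D^n=\Omega^n_{R_*}\otimes\Q$, which identifies $T_n$.

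Let $\mathcal{E}$ be the ring of homotopy classes of $R$-module endomorphisms of $T$. By \ref{endomorphisms}, the elements of $\mathcal{E}$ act on $\bigoplus_k\D^k$ by triangular matrices with scalar diagonal entries. Taking the diagonal gives a ring map
\[\delta:\mathcal{E}\to F^{n+1}.\]
Any product of $n+1$ elements of $\ker\delta$ induces zero on homotopy groups. Since $T$ is the cofiber of a map of free modules, the composite of two endomorphisms that induce zero is null. Hence $\ker\delta$ is a nilpotent ideal.

Let $\pi$ be an idempotent of $\mathcal{E}$. Then $\delta(\pi)$ is the characteristic function of a subset $S\subset\{0,\ldots,n\}$. The projection $\pi_S$ onto $\bigvee_{k\in S}T_k$ has the same image under $\delta$. Two idempotents that agree modulo a nilpotent ideal are conjugate, so the image of $\pi$ is equivalent to $\bigvee_{k\in S}T_k$. Nonzero orthogonal idempotents give nonempty disjoint subsets. This proves the last two claims.
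\end{proof}

\begin{rem}
Since $2^n>n+1$ for $n\geq2$, no variant of \eqref{conjecture} with $2^n$ nonzero $R$-module summands can hold. For $n=2$, the correct formula is
\[\THH(R)\simeq R\vee T_1\vee\Sigma^{2p^2+2p-2}L_0R,\]
where $T_1$ is indecomposable and $\pi_*T_1=\sum_jR_*\,d\ell_j$ is flat of rank two.
\end{rem}

\end{document}
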